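\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\BPn}{BP\langle n-1\rangle}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\colim}{colim}

\title[The Complex Bordism of Loop Spaces]{Finite Projective Dimension for the Complex Bordism of Loop Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

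\begin{abstract}
Conner and Smith proved that the complex bordism of a finite complex $X$ has finite projective dimension. We prove that this remains true for the loop space $\Omega X$. More precisely, if $\dim X\le 2p^n-n-1$, then $BP_*(\Omega X)$ is extended from the subring $\Z_{(p)}[v_1,\dots,v_{n-1}]$ and has projective dimension at most $n$. This bound is attained as soon as the dimension exceeds $2p^{n-1}$. A similar theorem holds for every homotopy pullback of finite-dimensional complexes.

We also show that, at every prime, only finitely many of Milnor's generators occur in the coaction of the dual Steenrod algebra on $H_*(\Omega X)$. In particular $Q_n$ acts trivially if $\dim X\le 2p^n$, which is sharp. At the prime $2$ we determine exactly which Steenrod operations vanish on the loop spaces of all complexes of a given dimension.
\end{abstract}

\maketitle

\section{Introduction}

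The complex bordism ring $MU_*$ is polynomial on infinitely many generators, but a finite complex $X$ sees only finitely many of them. In particular $MU_*(X)$ has finite projective dimension, by a theorem of Conner and Smith~\cite{CS}. At a prime $p$, this dimension measures how many of the classes $p,v_1,v_2,\dots$ interact in $X$, as Johnson and Wilson made precise~\cite{JW}. For infinite complexes it can be infinite, and Eilenberg--Mac\,Lane spaces provide examples~\cite{JW2}.

The loop space $\Omega X$ lies between these two situations. It is determined by finitely many cells, yet its homology can be very complicated. Anick found a finite complex for which $H_*(\Omega X;\Z)$ has torsion of all orders~\cite{AnickTorsion}. One would like to know how much of the finiteness of $X$ is retained by the stable homotopy type of $\Omega X$.

This has mostly been studied at primes that are large compared with $X$, in the wake of the work of McGibbon and Wilkerson~\cite{MW}. A question attributed to Wilkerson, which appears in Hovey's problem list~\cite{Hovey}, asks whether the reduced powers vanish on $H^*(\Omega X;\F_p)$ at such primes. Anick proved that $p$-th powers vanish~\cite{AnickHopf}, and Menichi extended this to homotopy fibres~\cite{Menichi}. At an arbitrary prime, Lannes and Schwartz showed that each single class in $H^*(\Omega X;\F_p)$ generates a finite module over the Steenrod algebra~\cite{LS}. That statement does not exclude any operation from acting nontrivially in some high degree.

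We settle the finiteness problem at an arbitrary prime, in two forms. Does the theorem of Conner and Smith hold for $\Omega X$? And does the Steenrod algebra act on $H^*(\Omega X;\F_p)$ through finitely many of Milnor's generators? We know of no earlier answer to either question. Both answers are affirmative, with bounds that depend only on $d=\dim X$ and are logarithmic in $d$.

For bordism, we prove that
\begin{equation}\label{eq:extended}
 BP_*(\Omega X)\;\cong\;BP_*\otimes_{\Z_{(p)}[v_1,\dots,v_{n-1}]}\BPn_*(\Omega X)
 \qquad\text{if } d\le 2p^n-n-1 .
\end{equation}
The projective dimension is then at most $n$, and it can equal $n$ whenever $d>2p^{n-1}$. For Steenrod operations, we prove that the coaction on $H_*(\Omega X;\F_p)$ involves only Milnor generators of degree less than $2p^n-1$, provided that $d\le 2p^n$. Under the same condition, the Atiyah--Hirzebruch spectral sequence for the Morava $K$-theory $K(n)_*(\Omega X)$ collapses. Both statements can fail for $d=2p^n+1$. For these results at a prime, $X$ need be neither finite nor simply connected.

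The obvious approach would be to filter $\Omega X$ by the Eilenberg--Moore spectral sequence. This controls operations only on the associated graded object, and an operation of large degree could jump over many stages of the filtration. Instead we first write down a module spectrum with the desired algebraic structure, and then prove that it is the right one. To do so, we let the loops of $X$ act on it. Such an action is a map out of $X$, so its construction meets obstructions only in dimensions up to $d$, however large the module is.

Our obstruction theory takes place in filtered spectra. It plays the finite global dimension of a coefficient ring against a gap in homotopy groups. This idea is familiar from algebraicity theorems in the style of Franke; see Patchkoria and Pstr\k{a}gowski~\cite{PP}. The filtration that we put on $BP$ is built from the spherical polynomial rings of Lurie~\cite{Rotation} and of Hahn and Wilson~\cite{HW}.

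\medskip
\noindent\textbf{Contents.}
Section~\ref{sec:special} treats two special cases. The first gives the lower bounds, and the second contains the method in its simplest form. Section~\ref{sec:filtered} introduces the filtered rings that we use. In Section~\ref{sec:length} we construct algebraic models for single modules, and in Section~\ref{sec:families} we make them vary over a complex. Section~\ref{sec:BP} supplies the filtration of $BP$. The main theorem, on homotopy pullbacks, is proved in Section~\ref{sec:main} and applied to loop spaces in Section~\ref{sec:loops}. Section~\ref{sec:remarks} discusses the limits of the results.

\medskip
\noindent\textbf{Notation.}
We work in the $\infty$-category of spectra~\cite{HA} and write $\otimes$ for the smash product. A \emph{ring} is an $E_1$-ring, and modules are left modules. A spectrum is \emph{$a$-connective} if its homotopy vanishes in degrees below $a$, and \emph{connective} means $0$-connective. Mapping spectra are denoted by $\hom$. For a space $Y$ we abbreviate $E\otimes\Sigma^\infty_+Y$ to $E\otimes Y$. A \emph{complex} is a CW complex, and a \emph{local system} on it is a functor out of its underlying $\infty$-groupoid. We fix a prime $p$, put $H=H\F_p$, and write $\pd$ for projective dimension.

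Two elementary facts are used throughout.
\begin{enumerate}
\item[(F1)] The spectrum of sections of a local system of $a$-connective spectra on a complex of dimension at most $d$ is $(a-d)$-connective. This follows by induction over the skeleta.
\item[(F2)] Let $E\to K$ be a map of connective rings with $1$-connective fibre. A map of connective $E$-modules is an equivalence if it becomes one after applying $K\otimes_E-$. Indeed, this functor preserves the lowest nonzero homotopy group of the cofibre.
\end{enumerate}

\section{Two Special Cases}\label{sec:special}

\subsection{Suspended Lens Spaces}

We begin with an example that shows which bounds one can hope for. Recall that the Milnor operations $Q_i$ have degree $2p^i-1$ and act as derivations~\cite{Milnor}. Their use in bounding projective dimension from below is classical; compare~\cite{JW2}.

\begin{proposition}\label{prop:lens}
Let $n\ge0$, let $L$ be the $2p^n$-skeleton of $B\Z/p$ in its standard cell structure, and let $X=\Sigma L$. Then $Q_0Q_1\cdots Q_n$ acts nontrivially on $H^*(\Omega X)$, and $\pd_{BP_*}BP_*(\Omega X)\ge n+1$.
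\end{proposition}

\begin{proof}
By the James splitting, $L^{\wedge(n+1)}$ is a stable retract of $\Omega X$. Let $u$ generate $H^1(L)$ and put $z=Q_0u$. Then $Q_iu=z^{p^i}$, $Q_iz=0$ and $z^{p^n}\ne0$. In the cohomology of $L^{\wedge(n+1)}$ we therefore have
\[
 Q_0\cdots Q_n(u_0\cdots u_n)=\pm\det\big(z_j^{p^i}\big)_{0\le i,j\le n}\ne0 .
\]

The dual Steenrod algebra is free over $H_*BP$. Hence $\pi_*(H\otimes_{BP}H)$ is its exterior quotient, dual to the subalgebra generated by the $Q_i$. So each $Q_i$ is represented by a map of $BP$-modules, and this map is zero on homotopy groups.

Now suppose that $\pd BP_*(Y)\le n$. Realising a free resolution builds $BP\otimes Y$ from $n+1$ layers of free $BP$-modules. By induction on the number of layers, a composite of $n+1$ module maps out of $BP\otimes Y$ is null if each of the maps is zero on homotopy groups. Thus $Q_0\cdots Q_n$ vanishes on $H^*(Y)$, and $Y$ cannot be $\Omega X$.
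\end{proof}

\subsection{Rings Close to $H$}

The second case concerns rings that agree with $H$ in a range. It will give the sharp bounds for Steenrod operations and for Morava $K$-theory.

\begin{proposition}\label{prop:field}
Let $E\to H$ be a map of connective rings whose fibre $I$ is $c$-connective, with $c\ge1$. If $X$ is a connected complex of dimension at most $c+2$, then $E\otimes\Omega X$ is a sum of suspensions of the $E$-module $E$.
\end{proposition}

\begin{proof}
The space $\Omega X$ is a disjoint union of copies of the loop space of the universal cover, so we may assume that $X$ is simply connected. Let $F(x)$ be the space of paths from the base point $x_0$ to $x$. Consider the local system $N=H\otimes F$ and its pointwise Postnikov truncations $N_{\le i}$. Let $V_i$ be a sum of copies of $E$ indexed by a basis of $H_i(\Omega X)$. Since $X$ is simply connected, the fibre of $N_{\le i}\to N_{\le i-1}$ is the constant system $\Sigma^iH\otimes_EV_i$.

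We construct a tower of local systems $M_i$ of $E$-modules, starting with $M_{-1}=0$. The fibre of $M_i\to M_{i-1}$ will be the constant system $\Sigma^iV_i$, and there will be compatible equivalences $H\otimes_EM_i\simeq N_{\le i}$. Given $M_{i-1}$, compose with the $k$-invariant to obtain
\[
 M_{i-1}\longrightarrow N_{\le i-1}\longrightarrow\Sigma^{i+1}H\otimes_EV_i .
\]
The obstruction to lifting this map to $\Sigma^{i+1}V_i$ is a map from $M_{i-1}$ to the constant system $\Sigma^{i+2}I\otimes_EV_i$. By (F1), the spectrum of sections of that system is $i$-connective. But $M_{i-1}$ is an iterated extension of the constant systems $\Sigma^jV_j$ with $j<i$, so the obstruction vanishes. We let $M_i$ be the fibre of a lift.

At a single point $x$ the lift is null, because its target is $(i+1)$-connective. Hence $M_i(x)\simeq M_{i-1}(x)\oplus\Sigma^iV_i$, compatibly with the projection. The limit $M$ of the tower therefore satisfies
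\[
 M(x)\simeq\prod_i\Sigma^iV_i\simeq\bigoplus_i\Sigma^iV_i .
\]
The maps $M\to M_i$ and $N\to N_{\le i}$ have $(i+1)$-connective fibres, so the induced map $H\otimes_EM\to N$ is an equivalence.

Finally, $E\otimes F$ is the free local system on one generator at $x_0$, namely the constant path. Lift the class of this path from $\pi_0N(x_0)$ to $\pi_0M(x_0)$. We obtain a map $E\otimes F\to M$ that reduces to the identity of $N$. It is an equivalence by (F2), and evaluation at $x_0$ proves the claim.
\end{proof}

\subsection{Plan for the General Case}

The last proof works because the Postnikov tower makes the action of the loops triangular. A generator is sent only to generators of at least the same degree. The homotopy of $E$ in high degrees therefore never enters an obstruction group.

For the map $BP\to\BPn$ we cannot ask for this much, since the coefficients $v_1,\dots,v_{n-1}$ do connect generators whose degrees are far apart. We will give these classes a \emph{weight} equal to their degree, and give $v_n,v_{n+1},\dots$ weight zero. Triangularity is replaced by the requirement that maps do not decrease weight. The obstructions then lie where degree exceeds weight by about $|v_n|$. There is a loss of $n$ in this estimate, because modules over $\BPn_*$ have resolutions of length $n$ instead of bases.

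\section{Filtered Spectra and Whitehead Towers}\label{sec:filtered}

A \emph{filtered spectrum} $Y$ is a sequence $\cdots\to Y^{w+1}\to Y^w\to\cdots$ indexed by the integers. Filtered spectra form a stable symmetric monoidal $\infty$-category under Day convolution. The underlying spectrum $|Y|=\colim_wY^w$ and the associated graded object $\gr^wY=Y^w/Y^{w+1}$ define symmetric monoidal functors that preserve colimits; see~\cite{Rotation}.

For a spectrum $A$, let $A^\flat$ be $A$ in weights $w\le0$ and zero in positive weights. This functor is symmetric monoidal and left adjoint to $Y\mapsto Y^0$. Tensoring with $A^\flat$ is tensoring with $A$ in each weight. We shift degree and weight together by setting $Y\tw k^w=\Sigma^kY^{w-k}$.

\begin{definition}
A filtered spectrum $Y$ is \emph{$a$-connective} if $Y^w$ is $(w+a)$-connective for all $w$.
\end{definition}

The connective filtered spectra are generated under colimits and extensions by the objects $\mathbb S^\flat\tw k$ with $k\in\Z$. Hence connectivities add under tensor products, and also under relative tensor products over a connective filtered ring.

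On connective filtered spectra, the functor $|-|$ has a right adjoint. It is the Whitehead tower
\[
 (\tau A)^w=\tau_{\ge w}A ,
\]
and it is lax symmetric monoidal. In particular, a connective filtered ring $\Lambda$ has a canonical ring map $\Lambda\to\tau|\Lambda|$. Likewise, a connective $\Lambda$-module $M$ has a canonical $\Lambda$-linear map $M\to\tau|M|$.

\begin{definition}\label{def:filtration}
Let $E\to K$ be a map of connective rings and let $c\ge1$. A \emph{$c$-filtration} of this map is a connective filtered ring $\Lambda$ with $\Lambda^0\simeq|\Lambda|=E$ such that the composite ring map $\Lambda\to\tau E\to\tau K$ has $c$-connective fibre.
\end{definition}

In weight zero, the condition says that $E\to K$ has $c$-connective fibre. If $K=H$ this is all that is needed, since we can take $\Lambda=E^\flat$.

\begin{lemma}\label{lem:section}
A $c$-filtration induces an isomorphism of graded rings $\bigoplus_w\pi_w(\Lambda^w)\cong K_*$. The maps $\Lambda^w\to E$ thus define a ring homomorphism $\sigma\colon K_*\to E_*$ which is a section of $E_*\to K_*$.
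\end{lemma}

\begin{proof}
The fibre of $\Lambda^w\to\tau_{\ge w}K$ has no homotopy in degrees $w$ and $w-1$. All the maps involved are multiplicative.
\end{proof}

\begin{convention}\label{conv}
In Sections~\ref{sec:length} and~\ref{sec:families} we fix a $c$-filtration $\Lambda$ of $E\to K$ and an integer $g$ with $0\le g<c$. We assume the following.
\begin{enumerate}
\item[(i)] Every nonnegatively graded $K_*$-module has a resolution of length at most $g$ by nonnegatively graded free modules.
\item[(ii)] The map $\sigma$ makes $E_*$ a flat right $K_*$-module.
\end{enumerate}
For a $\Lambda$-module $M$, we write $\overline M=\tau K\otimes_\Lambda M$.
\end{convention}

\section{Modules of Finite Length}\label{sec:length}

\begin{definition}
A $\Lambda$-module is \emph{free} if it is a sum of modules $\Lambda\tw k$ with $k\ge0$. It has \emph{length at most $g$} if it is the last term of a sequence
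\[
 0=M_{-1}\to M_0\to\cdots\to M_g
\]
in which the cofibre of $M_{s-1}\to M_s$ is $\Sigma^sP_s$ with $P_s$ free.
\end{definition}

The number of generators and their weights are unrestricted. The following estimates are nevertheless uniform.

\begin{lemma}\label{lem:estimates}
Let $M$ have length at most $g$.
\begin{enumerate}
\item[(i)] Both $M$ and $|M|$ are connective, and the fibre of $M\to\overline M$ is $c$-connective.
\item[(ii)] If $Y$ is an $a$-connective $\Lambda$-module, then the spectrum $\hom_\Lambda(M,Y)$ is $(a-g)$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements in (i) hold for $\Lambda\tw k$ and are preserved by sums, suspensions and extensions. For (ii), the spectrum $\hom_\Lambda(\Sigma^s\Lambda\tw k,Y)=\Sigma^{-s-k}Y^k$ is $(a-s)$-connective. Products and extensions of spectra preserve connectivity.
\end{proof}

We now lift a single $K$-module. The weights force the lifted resolution to have its coefficients in $\sigma(K_*)$.

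\begin{lemma}\label{lem:model}
For every connective $K$-module $N$, there is a $\Lambda$-module $M$ of length at most $g$ with an equivalence $\overline M\simeq\tau N$, such that
\[
 \pi_*|M|\cong E_*\otimes_{K_*}\pi_*N .
\]
Under this isomorphism, the map $\pi_*|M|\to\pi_*N$ is induced by $E_*\to K_*$.
\end{lemma}

We call such an $M$ a \emph{model} of $N$. Note that $K\otimes_E|M|\simeq N$.

\begin{proof}
Choose a free resolution of $\pi_*N$ of length at most $g$. Realise it by fibre sequences of connective $K$-modules
\[
 N_{s+1}\to C_s\to N_s\qquad(0\le s\le g).
\]
Here $N_0=N$ and $N_{g+1}=0$, each $C_s$ is a sum of modules $\Sigma^kK$, and each map $\pi_*C_s\to\pi_*N_s$ is surjective. Because of this surjectivity, the sequences remain fibre sequences after applying $\tau$. Also $\tau C_s\simeq\overline{P_s}$ for a free $\Lambda$-module $P_s$, since $\tau$ preserves sums and $\tau(\Sigma^kK)\simeq(\tau K)\tw k$.

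Let $M'_s$ be the fibre of the iterated boundary map $\tau N\to\Sigma^{s+1}\tau N_{s+1}$. Then $M'_{-1}=0$ and $M'_g=\tau N$, and there are cofibre sequences
\[
 \Sigma^{s-1}\overline{P_s}\to M'_{s-1}\to M'_s .
\]
The resulting maps $\overline{P_s}\to\overline{P_{s-1}}$ are, up to sign, the differentials of the resolution.

Suppose that we have constructed $M_{s-1}$, with layers $\Sigma^jP_j$ for $j<s$ and with $\overline{M_{s-1}}\simeq M'_{s-1}$. Let $J$ be the fibre of $M_{s-1}\to M'_{s-1}$. The obstruction to lifting the attaching map to a map $\Sigma^{s-1}P_s\to M_{s-1}$ lies in $\pi_{s-2}\hom_\Lambda(P_s,J)$. This group is zero, because $J$ is $c$-connective, $P_s$ is free and $s-2<c$. Let $M_s$ be the cofibre of a lift, and finally put $M=M_g$.

The finite filtration of $|M|$ gives a spectral sequence whose first page is the chain complex $\pi_*|P_\bullet|$. Its differentials come from maps $P_s\to P_{s-1}$. These have matrix entries in the groups
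\[
 \pi_0\hom_\Lambda(\Lambda\tw k,\Lambda\tw l)=\pi_{k-l}(\Lambda^{k-l}).
\]
By Lemma~\ref{lem:section}, the entries are determined by their images in $K_*$, and their images in $E_*$ are obtained from these by applying $\sigma$. The first page is therefore $E_*\otimes_{K_*}\pi_*C_\bullet$. By flatness its homology is $E_*\otimes_{K_*}\pi_*N$, concentrated in $s=0$. This gives the isomorphism. The last assertion can be checked on $\pi_*|P_0|$, which surjects onto $\pi_*|M|$, and there it holds by construction.
\end{proof}

\section{Lifting Local Systems}\label{sec:families}

Our construction of a model involves choices. The next statement says that they can be made coherently over any complex of small dimension.

\begin{mainlemma}\label{lem:family}
Let $B$ be a complex of dimension at most $c-g+1$, and let $N$ be a local system of connective $K$-modules on $B$. Then there is a local system $M$ of $\Lambda$-modules, all of length at most $g$, with an equivalence of local systems $\overline M\simeq\tau N$.
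\end{mainlemma}

\begin{proof}
We may assume that $B$ is connected. Choose a point $b$ and a model $W$ of $N(b)$. The local system $\tau N$ is classified by a map $B\to B\Aut_{\tau K}(\overline W)$, and we have to lift it to $B\Aut_\Lambda(W)$.

Consider the map of endomorphism rings
\[
 \hom_\Lambda(W,W)\longrightarrow\hom_{\tau K}(\overline W,\overline W)\simeq\hom_\Lambda(W,\overline W).
\]
By Lemma~\ref{lem:estimates}, its fibre is $(c-g)$-connective. It is thus bijective on $\pi_j$ for $j<c-g$ and surjective for $j=c-g$. As $c-g\ge1$, it is a ring isomorphism on $\pi_0$, so the invertible components on the two sides correspond. It follows that
\[
 B\Aut_\Lambda(W)\longrightarrow B\Aut_{\tau K}(\overline W)
\]
is bijective on $\pi_j$ for $j\le c-g$ and surjective for $j=c-g+1$. Every map from $B$ therefore lifts up to homotopy.
\end{proof}

\section{A Filtration of $BP$}\label{sec:BP}

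We need one fact about multiplicative structures. Let $e>0$ be even. The free ring $T=\bigoplus_{k\ge0}\mathbb S^{ke}$ on a generator of degree $e$, graded by $k$, admits the structure of a graded $E_2$-ring with the following property. If $U$ is an $E_2$-ring whose homotopy is concentrated in even degrees, then every class in $\pi_eU$ is the image of the generator under some $E_2$-map $T\to U$. See~\cite{Rotation}, \cite[Sections 4.1 and 4.2]{HW} and \cite[Section 3]{ABM}.

We apply this to the $E_\infty$-ring $U=MU_{(p)}$. Using Quillen's inclusion of $BP$, write
\[
 U_*=BP_*[\,x_j : j\ge1,\ j\ne p^i-1\,],\qquad BP_*=\Z_{(p)}[v_1,v_2,\dots],
\]
where $|x_j|=2j$ and $|v_i|=2p^i-2$.

\begin{lemma}\label{lem:onevariable}
Let $x$ be one of these generators, of degree $e$. There is a connective filtered $U^\flat$-algebra $\Lambda_x$ with $|\Lambda_x|=U$, such that $\gr^{ke}\Lambda_x\simeq\Sigma^{ke}U/x$ for $k\ge0$ and all other graded pieces vanish.
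\end{lemma}

\begin{proof}
Choose an $E_2$-map $T\to U$ that sends the generator to $x$. Filter $T$ by setting $\widetilde T^w=\bigoplus_{ke\ge w}\mathbb S^{ke}$. This passage from graded to filtered spectra is symmetric monoidal. So $\widetilde T$ is a filtered $E_2$-ring with $\widetilde T^0=T$, and the counit $T^\flat\to\widetilde T$ is an $E_2$-map. It makes $\widetilde T$ an algebra in the monoidal category of $T^\flat$-modules.

Base change along an $E_2$-map is monoidal~\cite[Section 7.1]{HA}. Hence $\Lambda_x=U^\flat\otimes_{T^\flat}\widetilde T$ is a $U^\flat$-algebra. Each $\widetilde T^w$ is a free $T$-module on its bottom class. Thus $\Lambda_x^w=\Sigma^{ke}U$ for the least $k\ge0$ with $ke\ge w$, and the transition maps are identities or multiplication by $x$. All the assertions follow.
\end{proof}

In particular, $U/x=\gr^0\Lambda_x$ is a $U$-algebra. With all tensor products taken over $U$, define the $U$-algebras
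\[
 E=\bigotimes_{j\ne p^i-1}U/x_j,\qquad R=\bigotimes_{i\ge n}U/v_i,\qquad K=E\otimes_UR .
\]
The composite $BP\to U\to E$ is an equivalence of homotopy ring spectra, and $K_*=\Z_{(p)}[v_1,\dots,v_{n-1}]$. We take $E\to K$ as our version of $BP\to\BPn$.

\begin{proposition}\label{prop:BP}
For $n\ge1$, the map $BP\to\BPn$ has a $c$-filtration that satisfies Convention~\ref{conv} with $c=2p^n-2$ and $g=n$.
\end{proposition}

\begin{proof}
With tensor products over $U^\flat$, set
\[
 \Lambda=E^\flat\otimes\Lambda_{v_1}\otimes\cdots\otimes\Lambda_{v_{n-1}},
 \qquad \Lambda'=\Lambda\otimes R^\flat .
\]
These filtered rings are connective, and their underlying rings are $E$ and $K$. They have no graded pieces in negative weights, so $\Lambda^0\simeq E$ and $(\Lambda')^0\simeq K$. The fibre of $U\to R$ is $c$-connective, and hence so is the fibre of $\Lambda\to\Lambda'$.

The quotient of $U$ by all its polynomial generators is $H\Z_{(p)}$. By Lemma~\ref{lem:onevariable}, the spectrum $\gr^w\Lambda'$ is thus a sum of copies of $\Sigma^wH\Z_{(p)}$, one for each monomial of degree $w$ in $v_1,\dots,v_{n-1}$. So the cofibre of $(\Lambda')^w\to K$ has homotopy only in degrees below $w$. Since $(\Lambda')^w$ is $w$-connective, the canonical ring map $\Lambda'\to\tau K$ is an equivalence. This shows that $\Lambda$ is a $c$-filtration.

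We have $n<2p^n-2$. The ring $K_*$ has global dimension $n$, and its nonnegatively graded projective modules are free. This gives (i). The map $E_*\to K_*$ is bijective in degrees below $|v_n|$, so the section $\sigma$ sends $v_i$ to $v_i$. Hence $E_*$ is a polynomial ring over $K_*$, which gives (ii).
\end{proof}

\section{The Main Theorem}\label{sec:main}

It remains to identify the modules that we have built with those that come from topology. As in Proposition~\ref{prop:field}, we do this by lifting generators and applying (F2).

\begin{theorem}[Extension of coefficients for homotopy pullbacks]\label{thm:main}
Let $E\to K$ have a $c$-filtration that satisfies Convention~\ref{conv}. Let $P$ be the homotopy pullback of a diagram of complexes $Y\xrightarrow{f}B\xleftarrow{h}Z$ with
\[
 \dim Y\le c,\qquad \dim B\le c-g+1,\qquad \dim Z\le c-g .
\]
Then $E_*(P)\to K_*(P)$ is surjective, and there is an isomorphism of $E_*$-modules
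\[
 E_*(P)\cong E_*\otimes_{K_*}K_*(P).
\]
\end{theorem}

\begin{proof}
Let $F$ be the local system on $B$ formed by the homotopy fibres of $f$. Main Lemma~\ref{lem:family} gives a local system $M$ of $\Lambda$-modules of length at most $g$ with $\overline M\simeq\tau(K\otimes F)$. In particular $|M|$ is pointwise connective and $K\otimes_E|M|\simeq K\otimes F$. The fibre of $|M|\to K\otimes F$ is therefore pointwise $c$-connective.

We first show that $|M|\simeq E\otimes F$. The system $E\otimes F$ is the left Kan extension along $f$ of the constant system $E$. So an $E$-linear map from it to a system $G$ is the same as a section of $f^*G$ over $Y$. By (F1) and the bound $\dim Y\le c$, the canonical map $E\otimes F\to K\otimes F$ lifts to $|M|$. After applying $K\otimes_E-$, the lift becomes the identity of $K\otimes F$. By (F2), it is an equivalence.

Next, form the $\Lambda$-module
\[
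 L=\colim_Z h^*M .
\]
It is connective, and $|L|\simeq\colim_Z(E\otimes h^*F)\simeq E\otimes P$. Let $W$ be a model of the $K$-module $K\otimes P$. We wish to lift the $\Lambda$-linear map
\[
 L\longrightarrow\tau(E\otimes P)\longrightarrow\tau(K\otimes P)\simeq\overline W
\]
to $W$. Let $J$ be the fibre of $W\to\overline W$, which is $c$-connective. The obstruction lies in $\pi_{-1}\hom_\Lambda(L,J)$. Now $\hom_\Lambda(L,J)$ is the spectrum of sections of the local system $z\mapsto\hom_\Lambda(M(h(z)),J)$. By Lemma~\ref{lem:estimates} and (F1), it is $(c-g-\dim Z)$-connective. So the obstruction vanishes, and a lift $L\to W$ exists.

On underlying spectra we obtain $E$-linear maps $E\otimes P\to|W|\to K\otimes P$ whose composite is the canonical one. The second map induces an equivalence $K\otimes_E|W|\simeq K\otimes P$. Hence the first is an equivalence by (F2). Both assertions now follow from Lemma~\ref{lem:model}.
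\end{proof}

\begin{corollary}\label{cor:pullback}
Let $n\ge1$, and let $P$ be a homotopy pullback of complexes of dimension at most $2p^n-n-2$. Then $BP_*(P)$ is extended from $\Z_{(p)}[v_1,\dots,v_{n-1}]$. In particular $\pd_{BP_*}BP_*(P)\le n$, and $v_m$ acts injectively on $BP_*(P)$ for every $m\ge n$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:BP}. Extension of scalars to the polynomial ring $BP_*$ preserves free resolutions, and the added variables act injectively.
\end{proof}

This covers all homotopy fibres of maps between finite-dimensional complexes. It also covers the free loop space of a finite-dimensional complex $X$, which is the homotopy pullback of $X\to X\times X\leftarrow X$.

\section{Loop Spaces}\label{sec:loops}

We now answer the two questions of the introduction.

\begin{theorem}[Bordism of loop spaces]\label{thm:bordism}
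Let $n\ge1$, and let $X$ be a connected complex of dimension at most $d$.
\begin{enumerate}
\item[(i)] If $d\le2p^n-n-1$, then \eqref{eq:extended} holds and $\pd_{BP_*}BP_*(\Omega X)\le n$.
\item[(ii)] If $2p^{n-1}<d\le2p^n-n-1$, then the maximum of $\pd_{BP_*}BP_*(\Omega X)$ over all such $X$ is exactly $n$. It is attained by a simply connected finite complex.
\item[(iii)] If $X$ is finite and simply connected, and $d\le2^{n+1}-n-1$, then $\pd_{MU_*}MU_*(\Omega X)\le n$.
\item[(iv)] For every such $X$ with $d\ge2$, we have $\pd_{MU_*}MU_*(\Omega X)\le d-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Theorem~\ref{thm:main} for the filtration of Proposition~\ref{prop:BP}, with $B=X$ and with $Y$ and $Z$ points. Part (ii) follows from (i) and Proposition~\ref{prop:lens}.

For (iii), note that (i) applies at every prime. The module $MU_*(\Omega X)$ is finitely generated in each degree. Let $S$ be the $n$-th syzygy in a free resolution with the same property. We have
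\[
 MU_*(\Omega X)_{(p)}\cong (MU_*)_{(p)}\otimes_{BP_*}BP_*(\Omega X),
\]
and $(MU_*)_{(p)}$ is free over $BP_*$. So $S_{(p)}$ is projective for every $p$. It follows that $\operatorname{Tor}_1^{MU_*}(\Z,S)=0$, and that $\Z\otimes_{MU_*}S$ is finitely generated and torsion-free in each degree. By the graded Nakayama lemma, any lift of a basis of $\Z\otimes_{MU_*}S$ is a basis of $S$.

For (iv), repeat Section~\ref{sec:BP} without localising. Write $MU_*=\Z[x_1,x_2,\dots]$, put $m=d-2$, and take
\[
 E=U=MU,\qquad K=R=\bigotimes_{j>m}U/x_j,\qquad \Lambda=\Lambda_{x_1}\otimes\cdots\otimes\Lambda_{x_m}.
\]
The proof of Proposition~\ref{prop:BP} applies with $K_*=\Z[x_1,\dots,x_m]$, $c=2m+2$ and $g=m+1$. Since $c-g+1=d$, Theorem~\ref{thm:main} shows that $MU_*(\Omega X)$ is extended from $K_*$. Its projective dimension is therefore at most $g=d-1$.
\end{proof}

Let $A_*$ be the dual Steenrod algebra. For $n\ge1$, let $A_*[n]$ be the subalgebra generated by the Milnor generators of degree less than $2p^n-1$. For odd $p$ these generators are $\tau_0,\dots,\tau_{n-1}$ and $\xi_1,\dots,\xi_n$. For $p=2$ they are $\xi_1,\dots,\xi_n$. This is a Hopf subalgebra, so it is closed under the conjugation $\chi$.

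We use Mahowald's Thom spectrum $y(n)$; see~\cite{Mahowald,MRS}. It is a connective $E_1$-ring with $\pi_0y(n)=\F_p$, and the truncation map $y(n)\to H$ identifies $H_*y(n)$ with $A_*[n]$. Its fibre is consequently $(2p^n-2)$-connective.

\begin{theorem}[Steenrod operations on loop spaces]\label{thm:steenrod}
Let $n\ge1$, and let $X$ be a connected complex of dimension at most $2p^n$. Then the coaction $\psi$ satisfies
\[
 \psi\big(H_*(\Omega X)\big)\subseteq A_*[n]\otimes H_*(\Omega X).
\]
For every $m\ge n$, the operation $Q_m$ vanishes on $H^*(\Omega X)$, and the Atiyah--Hirzebruch spectral sequence for $K(m)_*(\Omega X)$ collapses. Each of these statements fails for some simply connected finite complex of dimension $2p^n+1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:field}, the module $y(n)\otimes\Omega X$ is free. Hence every $a\in H_*(\Omega X)$ lifts to a class $\tilde a\in\pi_*(y(n)\otimes\Omega X)$. The Hurewicz image of $a\in\pi_*(H\otimes\Omega X)$ in $A_*\otimes H_*(\Omega X)$ is $(\chi\otimes1)\psi(a)$. It is also the image of the Hurewicz class of $\tilde a$, so it lies in $A_*[n]\otimes H_*(\Omega X)$. As $\chi$ preserves $A_*[n]$, the first claim follows. It implies that $Q_m$ vanishes, because $Q_m$ pairs trivially with $A_*[n]$.

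Connective Morava $K$-theory $k(m)$ admits an $E_1$-structure~\cite{Angeltveit}, and the fibre of $k(m)\to H$ is $(2p^m-2)$-connective. By Proposition~\ref{prop:field} again, $k(m)_*(\Omega X)\to H_*(\Omega X)$ is surjective. So all classes in $H_*(\Omega X)$ are permanent cycles for $k(m)$, and hence for $K(m)$. The differentials are $v_m$-linear, so they all vanish.

For the complex in Proposition~\ref{prop:lens}, the operation $Q_n$ is nonzero. Up to a unit, the first possible differential for $K(n)$ is $v_nQ_n$. All three statements therefore fail for it.
\end{proof}

At the prime $2$ the theorem accounts for every operation that vanishes.

\begin{corollary}
Let $p=2$, $n\ge1$ and $2^n<d\le2^{n+1}$. A Steenrod operation vanishes on $H^*(\Omega X)$ for all connected complexes $X$ of dimension at most $d$ if and only if it is a sum of Milnor basis elements $Sq(r_1,r_2,\dots)$, each of which has $r_j\ne0$ for some $j>n$.
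\end{corollary}

\begin{proof}
These basis elements vanish by Theorem~\ref{thm:steenrod}. For the converse, take $X=\Sigma\mathbb RP^{2^n}$. Every smash power of $\mathbb RP^{2^n}$ is a stable retract of $\Omega X$. In the $k$-th one, consider the product $u_1\cdots u_k$ of the classes of degree one.

If $k\ge r_1+\dots+r_n$, then $Sq(r_1,\dots,r_n)$ sends this class to the sum of all monomials in which exactly $r_j$ exponents equal $2^j$ for each $j$, and the remaining exponents equal $1$. These monomials are nonzero, and different sequences $(r_1,\dots,r_n)$ give disjoint sets of monomials. So every nonzero sum of such operations acts nontrivially once $k$ is large.
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

We have shown that the dimension of a complex bounds the number of generators $v_i$, and of Milnor generators, that are needed to describe its loop space in all degrees at once. We close with three comments.

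First, the theorems limit how universal such loop spaces can be. A single one can carry torsion of every order~\cite{AnickTorsion}. But no finite-dimensional complex has a loop space that contains a suspension of every finite complex as a stable retract. By Theorem~\ref{thm:steenrod}, if $\dim X\le2^{n+1}$, then no suspension of $\mathbb RP^{2^{n+1}}$ is a stable retract of $\Omega X$.

Second, the results cannot be iterated. Every $Q_n$ acts nontrivially on the homology of $\Omega^2S^3$, as is reflected in its Morava $K$-theories~\cite{Yamaguchi}. The relevant local system then lives on $\Omega S^3$, which is infinite-dimensional, and Main Lemma~\ref{lem:family} does not apply.

Third, two small gaps remain in the numerical bounds. For $2p^n-n\le d\le2p^n$, our results show that the largest projective dimension of $BP_*(\Omega X)$ is $n$ or $n+1$, and we do not know which. At odd primes, the examples of Proposition~\ref{prop:lens} involve all the generators of $A_*[n]$ except $\xi_n$ in dimension $2p^{n-1}+1$. We have not determined the least dimension of $X$ for which $\xi_n$ can occur.

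\end{document}
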